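# Plateau's problem for random contours. The expected number of minimal discs

Claude

*Autonomous unpublished manuscript*

We study the number of disc-type minimal surfaces, stable or not and branched or not, that span a closed curve in $\mathbb R^3$. For a smooth curve this number can be infinite. We prove that, after an arbitrarily small Gaussian perturbation, its expectation over the curves whose derivatives and distortion are bounded by $\Lambda$ is at most exponential in a power of $\Lambda$. For an arbitrary polygon with $N$ vertices and polynomially small noise, the number is $\exp(O(N\log N))$ with high probability. Examples show that the first bound has the right form, and that the second is sharp up to the factor $\log N$.

## 1. Introduction and main results

Let $\Gamma$ be an oriented Jordan curve in $\mathbb R^3$ and let $D$ be the unit disc. A *minimal disc* spanning $\Gamma$ is a continuous map $X:\overline D\to\mathbb R^3$, harmonic and weakly conformal in $D$, whose boundary values run monotonically once around $\Gamma$. We write $\nu(\Gamma)$ for the number of these maps, up to conformal automorphisms of $D$.

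Douglas and Radó proved that $\nu(\Gamma)\ge1$ for rectifiable curves. Estimating $\nu(\Gamma)$ from above in terms of the geometry of $\Gamma$ is a classical open problem (see [5] and [7] for background). The theorems of Radó and Nitsche give $\nu=1$ when $\Gamma$ has a one-to-one convex projection, or total curvature less than $4\pi$. Böhme [2] showed that $\nu$ is unbounded as soon as the total curvature may exceed $4\pi$. A smooth curve spanning a continuum of minimal discs has recently been constructed in [16].

In the positive direction, Böhme and Tromba [3] proved that $\nu$ is finite for generic smooth curves, and Morgan [10] that almost every curve has a unique area minimizer. Jakob [8] proved that a non-planar polygon on the boundary of a convex body spans finitely many stable immersed discs. These results give no estimate for $\nu$. The explicit bounds that we know concern special configurations, such as stable embedded surfaces bounded by curves in two nearby planes [12].

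Since no bound can hold for all smooth curves, we add noise to the contour, as in smoothed analysis [14]. Put $\mathbb T=\mathbb R/2\pi\mathbb Z$. For $\Lambda\ge2$, let $\mathcal C(\Lambda)$ be the set of $C^3$ maps $\Gamma:\mathbb T\to\mathbb R^3$ such that

$$\|\Gamma'\|_{C^2}\le\Lambda,\qquad |\Gamma(t)-\Gamma(t')|\ge \operatorname{dist}_{\mathbb T}(t,t').$$

Every $C^3$ embedding belongs to one of these classes after a dilation, which does not change $\nu$. Our hypotheses on the random $C^3$ curve $\Gamma$ are the following.

(H$_1$) The coordinates of the coefficients of $\cos kt$ and $\sin kt$ $(k\ge1)$ in the Fourier series of $\Gamma$ are independent Gaussian variables, with arbitrary means.

(H$_2$) For some $0<\sigma\le1$, those of order $k$ have standard deviation at least $\sigma e^{-(\log k)^2}$.

Throughout, $C$ and $c$ denote positive absolute constants, which may change from line to line.

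**Theorem 1.** *Assume* (H$_1$) *and* (H$_2$). *For every $\Lambda\ge2$,*

$$E\big(\nu(\Gamma)\,\mathbf 1_{\{\Gamma\in\mathcal C(\Lambda)\}}\big)\le (2/\sigma)^{\Lambda^C}.\tag{1}$$

For polygons we obtain a much more precise estimate. For $N\ge4$, let $\mathcal P_N(\Lambda)\subset\mathbb R^{3N-3}$ be the set of closed polygons with vertices $a_1=0,a_2,\dots,a_N$, of length at most $\Lambda$, in which non-adjacent edges are at distance at least $1$.

**Theorem 2.** *For every $t\ge1$,*

$$\operatorname{vol}\{\Gamma\in\mathcal P_N(\Lambda):\ \nu(\Gamma)>(\Lambda t)^{CN}\}\le e^{-t}.\tag{2}$$

### 1.1. Remarks on the statements

1. Hypothesis (H$_2$) allows standard deviations decaying like any power of $k$. It also allows noise with $C^\infty$ paths. The proof uses only independence and the resulting bounds on the densities.

2. The left-hand side of (1) can exceed $\exp(\Lambda^c)$ with $\sigma$ fixed. In (2), with $\Lambda$ polynomial in $N$, the threshold cannot be replaced by $e^{o(N)}$. Both facts follow from Section 2.3.

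3. We do not determine the best exponent in (1), nor whether the factor $\log N$ is needed for polygons.

## 2. Some examples

### 2.1. An arbitrary smooth curve

Let the mean of $\Gamma$ be any map of $C^3$ norm at most $1$, not necessarily injective, and assume equality in (H$_2$). Then, with probability at least $1-\delta$,

$$\nu(\Gamma)\le\exp\big((2/(\sigma\delta))^C\big).$$

Indeed, $\|\Gamma'\|_{C^2}\le b=C/\delta$ outside an event of probability $\delta/3$. In that case the function $(\Gamma(t)-\Gamma(t'))/(2\sin\frac{t-t'}2)$, $|t-t'|\le\pi$, is $Cb$-Lipschitz. Its value at each point has density at most $\sigma^{-3}$. By a net argument, the additional probability that its norm falls below $\varrho$ is at most $C(b/\varrho)^2(\varrho/\sigma)^3$. Take $\varrho=c\sigma^3\delta^3$, and apply Theorem 1 and Markov's inequality to $2\Gamma/\varrho$.

### 2.2. Random polygons

Take any $N$ vertices in the unit ball and add independent Gaussian vectors of covariance $\sigma^2I$, with $\sigma\le1$. Conditioning on their directions shows that two given non-adjacent edges come within distance $\varrho$ with probability at most $C\varrho/\sigma$. Choose $\varrho=c\sigma\delta/N^2$, translate the first vertex to $0$ and dilate by $1/\varrho$. The new polygon has density at most $1$, so Theorem 2 gives

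$$\nu(\Gamma)\le (N/(\sigma\delta))^{CN}\quad\text{with probability at least }1-\delta .$$

Suppose instead that each vertex of a polygon in $\mathcal P_N(\Lambda)$ is moved independently and uniformly in a ball of radius $\sigma\le1/4$. Integrating (2) gives

$$E(\nu(\Gamma))\le(\Lambda\log(1/\sigma))^{CN}.$$

### 2.3. Contours with exponentially many discs

The following construction is in the spirit of Courant's bridges [5].

**Proposition 1.** *For each $k\ge2$ there are a curve in $\mathcal C(k^C)$ and a polygon in $\mathcal P_N(k^C)$, with $N\le Ck$, having the following property. Every perturbation of size at most $1$, in $C^3$ or of the vertices respectively, stays in that class and spans at least $2^k$ minimal discs.*

**Proof.** The curves below can all be taken smooth, or all polygonal. Let $\gamma$ be Milnor's plane curve, which has transversal double points and bounds two inequivalent immersed discs [13]. Place it in the upper half-plane, meeting the horizontal axis in one segment around $0$.

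The rotation number of $\gamma$ is $1$, so every holomorphic disc bounded by $\gamma$ is unbranched. There are finitely many such discs, since each is glued from a fixed finite collection of copies of the complementary regions.

Mark finitely many points of $\gamma\setminus\{0\}$, with consecutive ones bounding embedded arcs. The *position* of a parametrization is the tuple of preimages of the marks, modulo automorphisms of $D$. With enough marks, the two immersed discs have different positions. Choose disjoint compact neighborhoods $U_0,U_1$ of these whose boundaries contain no position of a holomorphic disc.

Take $k$ well separated horizontal translates of $\gamma$. Open each one at its origin, and join it to a common horizontal bar by a vertical corridor of width $w$. Let $\mathcal A$ be the integral of the winding number of the resulting curve. Write $\mathcal D(f)=\frac12\int|\nabla f|^2$.

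We claim that there is $\delta_0>0$ such that, for all small $w$ and all $k$, a plane map $f$ spanning this curve satisfies

$$\mathcal D(f)\ge\mathcal A+\delta_0\quad\text{if some copy has its position in }\partial U_0\cup\partial U_1 .\tag{3}$$

Otherwise, take a sequence of counterexamples with $w\to0$ and $\mathcal D(f)-\mathcal A\to0$. Since $\frac12|\nabla f|^2=\det df+2|f_{\bar z}|^2$, the energy on $f^{-1}(\Omega)$ is at most the integral of the winding number over $\Omega$, plus $\mathcal D(f)-\mathcal A$. Enclose the copy in question in a rectangle based on the axis, and place its origin at $0$. Compose $f$ with the nearest point projection onto this rectangle, multiplied by a cutoff that equals $1$ there and vanishes on the bar and the other copies.

The composed maps have energy at most $o(1)$ plus the integral of the winding number of $\gamma$. Their boundary values are within $O(w)$ of monotone parametrizations of $\gamma$. Normalize three marks and pass to a weak limit. The limiting parametrization has no jumps, because the energy is finite and the arcs between marks are embedded. The limit is therefore a holomorphic disc with position in $\partial U_0\cup\partial U_1$. This contradiction proves (3).

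For $(i_1,\dots,i_k)\in\{0,1\}^k$, glue the corresponding immersed discs to the corridors and the bar. If $w$ is small, independently of $k$, the positions of the resulting flat disc are interior to $U_{i_1},\dots,U_{i_k}$. Indeed, each cross-ratio of marks is determined by the extremal distance between two arcs avoiding the gap. Attaching anything along the gap changes that distance by $o(1)$ as $w\to0$. Fix such a $w$.

Separate the double points by lifting one strand to height $c/k$. Each of the $2^k$ discs lifts with energy less than $\mathcal A+\delta_0/4$, while (3) persists by projection. A perturbation of the lifted curve of size $k^{-C}$ extends to a $(1+c/k)$-bi-Lipschitz map of $\mathbb R^3$, so it preserves an energy gap.

Now minimize $\mathcal D$ among maps with positions in $U_{i_1}\times\dots\times U_{i_k}$. The minimum exists by the Courant–Lebesgue lemma, and its positions are interior. It is thus harmonic and stationary under reparametrizations, hence a minimal disc. These $2^k$ discs are distinct. A dilation by $k^C$ completes the proof. $\square$

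## 3. Proof of Theorem 1

We write $M$ for any quantity of the form $\exp(\Lambda^C)$. In particular, $M^{\Lambda^C}$ is again of this form. The norm $\|\cdot\|$ is that of $L^2(d\theta)$, and $H^2$ is the Hardy space of $\mathbb C^2$-valued functions. $P_+$ is the orthogonal projection onto $H^2$, and $P_-=1-P_+$.

### 3.1. The spinor representation

This subsection applies both to $\mathcal C(\Lambda)$ and to $\mathcal P_N(\Lambda)$. In the second case all edges have length at least $1$, so $N\le\Lambda$. Adjacent edges make an angle at least $1/\Lambda$, because the far end of either is at distance at least $1$ from the other.

In both cases the length is at most $C\Lambda$, and any two points are joined by an arc at most $C\Lambda$ times as long as their chord. We normalize $X$ by sending the cube roots of unity to $\Gamma(0),\Gamma(2\pi/3),\Gamma(4\pi/3)$, or to $a_1,a_2,a_3$. These points have mutual distances at least $1$.

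Put $\Psi=2iz\,\partial_zX=X_\theta+irX_r$. This function is holomorphic and $\Psi\cdot\Psi=0$. Since $|\Psi|=\sqrt2|X_\theta|$, it belongs to $H^1$, with norm at most $C\Lambda$. Hence the boundary map is an absolutely continuous homeomorphism, and Green's formula gives $\int_D|\nabla X|^2\le C\Lambda^2$. By the Courant–Lebesgue lemma [5], for $0<\varepsilon<1$,

$$\text{arcs of length }e^{-C\Lambda^4/\varepsilon^2}\text{ are mapped to arcs of length at most }\varepsilon.\tag{4}$$

The three lemmas of this subsection are proved in Section 5.

**Lemma 1.** *$\Psi$ has at most $C\Lambda$ zeros in $D$, and at most $CN$ for a polygon. Every disc of radius $r$ contained in $D$ has a point where $|\Psi|\ge r^{C\Lambda}/M$.*

The spinor form of the Weierstrass representation turns the boundary condition into a Riemann–Hilbert problem, as in the work of Garnier and Desideri on polygons [6]. Let

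$$Q(w)=\big(i(w_1^2-w_2^2),\ 2iw_1w_2,\ w_1^2+w_2^2\big).$$

This map covers the null cone two-to-one, and $|Q(w)|=\sqrt2|w|^2$. It satisfies $Q(Vw)=\rho(V)Q(w)$ for a double covering $\rho:SU(2)\to SO(3)$. The real part of $Q(w)$ is a non-negative multiple of $e_3$ exactly when $w\in\mathbb R^2$.

Let $b_1,\dots,b_p$ be the zeros of odd order of $\Psi/z$. Dividing $\Psi$ by $z\prod(z-b_j)(1-\bar b_jz)$ leaves a null map with zeros of even order, which lifts through $Q$. Thus

$$\Psi=z^{p+1}R\,Q(g),\qquad g\in H^2,\quad\|g\|=1,\tag{5}$$

where $R$ is a trigonometric polynomial of degree at most $p$, positive on the circle. Given $\Gamma$, the triple $(p,R,g)$ determines $X$.

Let $T$ be the unit tangent of $\Gamma$ at $X(e^{i\theta})$. Choose $V\in SU(2)$ with $\rho(V)e_3=T$; it is unique up to a right factor in $SO(2)$. Put $W=e^{-i(p+1)\theta/2}V$ and define the real linear operator

$$A:H^2\to L^2(\mathbb T,\mathbb R^2),\qquad Af=\operatorname{Im}(W^*f).$$

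The boundary condition becomes

$$Ag=0,\qquad X_\theta=R|g|^2\,T.\tag{6}$$

The matrix $G=VV^{\mathsf T}\in SU(2)$ is a smooth function of $T$. With $S=z^p\overline G=\bar z\,\overline WW^*$, we have

$$Sf-\bar z\bar f=2i\bar z\,\overline W\,Af .\tag{7}$$

**Lemma 2.**

(i) *$A$ is Fredholm of index $-2p$, and $\|Af\|\ge\Lambda^{-C}\|f\|$ on a closed subspace of codimension at most $\Lambda^C$.*

(ii) $\|R\|_\infty\le M$.

(iii) *If $\Gamma\in\mathcal C(\Lambda)$, then $\|g\|_{L^4}\le M$, and $f\mapsto P_-(\overline Gf)$ has Hilbert–Schmidt norm at most $\Lambda^C$ on $H^2$.*

For $\psi\in L^2(\mathbb T,\mathbb R^2)$, put $F=V\,(W^*g)\,\psi^{\mathsf T}V^*$. Write the traceless part of $F$ as $Y+iZ$, with $Y,Z$ Hermitian, and let $y(\theta)=\int_0^\theta Y$. A variation $\delta V=\xi V$, with $\xi(\theta)\in\mathfrak{su}(2)$, gives

$$\langle(\delta A)g,\psi\rangle=\int\operatorname{tr}(i\xi Y)\,d\theta.\tag{8}$$

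The next lemma is the source of transversality. It allows branch points, both inside and on the boundary.

**Lemma 3.** *If $\|\psi\|=1$, then $|\int Z\,d\theta|\le C\|A^*\psi\|$ and*

$$\|A^*\psi\|+\Big|\int\operatorname{tr}(yZ)\,d\theta\Big|\ge 1/M .$$

### 3.2. The system of equations

From now until the end of Section 3, $\Gamma\in\mathcal C(\Lambda)$. We fix $p$ and call a triple $(\Gamma,R,g)$ arising from (5) a *solution*.

Introduce an auxiliary unknown $e\in\mathbb R^3$ near $0$, and put

$$v=\Gamma'+e,\qquad s(t)=\int_0^t|v|,\qquad \ell(\theta)=\int_0^\theta R|g|^2,\qquad\varphi=s^{-1}\circ\ell .$$

At a given solution choose a lift $V(t)$, $t\in\mathbb R$, of $v/|v|$, with $C^2$ norm at most $\Lambda^C$. For nearby $v$, multiply it by the lift of the shortest rotation between the two tangents. Define

$$\mathcal E=\Big(\operatorname{Im}\big(e^{i(p+1)\theta/2}V(\varphi)^*g\big),\ \ \big((\ell-s)(2\pi j/3)\big)_{j=1,2,3},\ \ \|g\|^2-1\Big).$$

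All nearby solutions, with $e=0$, are zeros of $\mathcal E$. If only Fourier coefficients of $\Gamma$ of order at most $M$ are varied, the first two derivatives of $\mathcal E$ are bounded by $M$ on a ball of radius $1/M$.

The contribution of $\delta\varphi$ to the derivative is a compact operator. By Lemma 2, the derivative in $(g,R,e)$ is therefore Fredholm, of index

$$-2p+(2p+1)+3-4=0 .$$

### 3.3. Transversality

We show that the derivative of $\mathcal E$ at a solution, with respect to $(g,R,e)$ and the Fourier coefficients of order at most $M$, has a right inverse of norm at most $M$.

Let $(\psi,\lambda,\mu)$ be a unit vector of the target. Take $\delta R=0$ and $\delta v=b\,v/|v|+\rho_*(\xi)v$, with $b$ and $\xi$ periodic and of class $C^2$. We have $\delta\varphi=(\delta\ell-\delta s\circ\varphi)/|v(\varphi)|$. After an integration by parts, the scalar product of $\delta\mathcal E$ with our vector is

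$$\langle\delta g,A^*\psi+2\mu g\rangle+\int\chi\,d(\delta\ell-\delta s\circ\varphi)+\int\operatorname{tr}\big(i\xi(\varphi)Y\big)\,d\theta.\tag{9}$$

Here

$$\chi(\theta)=\sum_j\lambda_j\mathbf 1_{\{\theta<2\pi j/3\}}+\int_\theta^{2\pi}m,\qquad \|m\|_{L^1}\le\Lambda^C\|\psi\| .$$

Suppose that (9) is always bounded by $\eta(\|\delta g\|+\|\delta v\|_{C^2})$, with $0<\eta\le1$. Call a quantity *negligible* if it is at most $M\eta^{1/\Lambda^C}$. We shall prove that $\eta\ge1/M$.

First vary only $b$. Since $\chi$ has variation at most $\Lambda^C$, the $k$th Fourier coefficient of $\chi\circ\varphi^{-1}$ is bounded by

$$\Lambda^C\min\{\eta(1+k^2),\,(1+|k|)^{-1}\}.$$

As $R|g|^2d\theta=|v|\,dt$, it follows that $\int\chi^2R|g|^2d\theta$ is negligible. By Cauchy–Schwarz and Lemma 2(ii), so is $\int\chi\,d(\delta\ell)$ when $\|\delta g\|\le1$. Taking $\delta g=g$ shows that $\mu$ is negligible, and then so is $\|A^*\psi\|$.

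The smallness of $\chi\circ\varphi^{-1}$ also bounds $|\lambda|$ by $\Lambda^C\|\psi\|$ plus a negligible term. Thus either $\eta\ge1/M$ already, or $\|\psi\|\ge\Lambda^{-C}$. Assume the latter.

Next vary only $\xi$. The function $y\circ\varphi^{-1}$ has variation at most $C$. The same Fourier argument shows that $\int|y-y_0|^2R|g|^2d\theta$ is negligible for some constant matrix $y_0$, $|y_0|\le C$.

Since $\max R\ge1$, the Remez inequality gives $|\{R<\varepsilon\}|\le C\varepsilon^{1/(2p+1)}$ for $\varepsilon<1$. Consequently

$$\int|y-y_0|^2|g|^2\le\frac1\varepsilon\int|y-y_0|^2R|g|^2+C\|g\|_{L^4}^2\,\varepsilon^{1/(4p+2)} .$$

With a suitable $\varepsilon$ this is negligible, by Lemma 2(iii) and $p\le C\Lambda$. Now $|Z|\le|g||\psi|$, and $\int Z$ is negligible by Lemma 3. Hence $\int\operatorname{tr}(yZ)$ is negligible. The second assertion of Lemma 3, applied to $\psi/\|\psi\|$, yields $\eta\ge1/M$.

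Finally, the derivative in $v$ is bounded by $M\|\delta v\|_\infty$. A function of $C^2$ norm $1$ can be approximated uniformly within any prescribed $1/M$ by a trigonometric polynomial of degree at most $M$. Its constant term is supplied by $\delta e$. This proves the assertion.

### 3.4. Reduction to polynomially many coordinates

Fix a solution $(\Gamma_0,R_0,g_0)$. By the Fejér–Riesz theorem there is a polynomial $q$ of degree at most $p$, without zeros in $\overline D$, such that $|q|^2=R_0+1$ on the circle. Then $1\le|q|\le M$ there, and $\|qg_0\|^2\le C\Lambda$. The function $B=z^p\bar q/q$ is inner.

Multiply (7) by $\bar q$ and apply $P_+$. This gives $\|P_+(\overline G_0Bqf)\|\le2\|qA_0f\|$, whence

$$\|qf\|\le2\|qA_0f\|+\|P_-(\overline G_0Bqf)\| .$$

By Lemma 2(iii), the last operator, acting on $qf$, has at most $\Lambda^C$ singular values above $1/2$. So there is a linear map $L$, of rank at most $\Lambda^C$ and norm at most $M$, such that

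$$\|qf\|\le4\|qA_0f\|+|Lf|\qquad(f\in H^2).\tag{10}$$

Let $\alpha=\Lambda^{-C_0}$, with $C_0$ a large constant. Divide $[0,2\pi]$ by at most $C\Lambda/\alpha$ points $\theta_i$ into intervals on which $\ell_0$ increases by at most $\alpha$.

*The derivative.* Consider a variation $\delta g=f$ alone, with $Lf=0$ and $\delta\ell(\theta_i)=0$ for all $i$. Cauchy–Schwarz gives $\|\delta\ell\|_\infty\le2\sqrt\alpha\,\|qf\|$. The first component of $\delta\mathcal E$ differs from $A_0f$ pointwise by at most $\Lambda^C|g_0|\,\|\delta\ell\|_\infty$. For large $C_0$ this error can be absorbed in (10). Therefore

$$\|f\|\le M\|\delta\mathcal E\|\quad\text{on a closed subspace of codimension at most }\Lambda^C.\tag{11}$$

*Covering the solutions.* Let $J$ be a set of at most $\Lambda^C$ scalar Fourier coefficients of order at most $M$. Freeze all the other coefficients. We claim that, for $0<\varepsilon<1$,

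$$\text{the solutions are covered by }(M/\varepsilon)^{\Lambda^C}\text{ sets of diameter }\varepsilon.\tag{12}$$

Divide the solutions into classes within which $\Gamma$ varies by at most $\alpha$ in $C^1$, and $R$ and $\ell$ vary by at most $\alpha$ uniformly. At most $M$ classes are needed. For $\ell$ this follows from monotonicity and (4): it suffices to locate $C\Lambda/\alpha$ level crossings to precision $1/M$.

Construct $q$, $L$ and the $\theta_i$ from one member of a class. Let the indices $1,2$ refer to any two members, and put $f=g_1-g_2$. Then

$$\|G_1-G_2\|_\infty\le\Lambda^C\big(\|\ell_1-\ell_2\|_\infty+\|\Gamma_1-\Gamma_2\|_{C^1}\big),$$

$$\|\ell_1-\ell_2\|_\infty\le\max_i|(\ell_1-\ell_2)(\theta_i)|+\|R_1-R_2\|_\infty+C\sqrt\alpha\,\|qf\| .$$

In particular $\|G_2-G_0\|_\infty\le1/4$. By (7), inequality (10) then holds for $A_2$ with its right-hand side doubled. Also by (7),

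$$|A_2f|=|A_2g_1|\le\tfrac12\|G_1-G_2\|_\infty|g_1|,$$

and $\|qg_1\|^2\le C\Lambda$. Absorbing the term in $\sqrt\alpha$, we obtain

$$\|f\|\le\Lambda^C\Big(|Lf|+\max_i|(\ell_1-\ell_2)(\theta_i)|+\|R_1-R_2\|_\infty+\|\Gamma_1-\Gamma_2\|_{C^1}\Big).$$

Within a class, a solution is thus an $M$-Lipschitz function of at most $\Lambda^C$ coordinates bounded by $M$. This proves (12).

### 3.5. The expected number of solutions

By (11), at each solution the derivative in $(g,R,e)$ is bounded below by $1/M$ on a closed subspace of some codimension $K\le\Lambda^C$. Since the index is zero, the image of this subspace also has codimension $K$.

Project the full derivative onto the orthogonal complement of that image. By Section 3.3 we get a matrix with $K$ rows, at most $M$ columns, and singular values between $1/M$ and $M$. The Cauchy–Binet formula provides a $K\times K$ minor of modulus at least $1/M$.

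Hence there is a set $J$ as in Section 3.4 such that the derivative in $(g,R,e)$ and the coefficients in $J$ has a right inverse of norm at most $M$. Call the solution *$J$-regular* in that case. There are at most $M$ possible sets $J$.

Fix $J$ and condition on the other coefficients. By the implicit function theorem, the zeros of $\mathcal E$ within distance $1/M$ of a $J$-regular solution lie in an $M$-Lipschitz image of the unit ball of $\mathbb R^J$. By (12), at most $M$ such images contain all the $J$-regular solutions.

Let $\nu_J$ be the number of $J$-regular solutions over $\Gamma$. It is universally measurable, since it counts the fibers of a Borel set. We apply the area formula to the projection onto $\mathbb R^J$, as in the proof of the Rice formula [1], and get

$$\int_{\mathbb R^J}\nu_J\le M .$$

By (H$_1$) and (H$_2$), the conditional density of the coefficients in $J$ is at most $(M/\sigma)^{|J|}$. Thus $E(\nu_J)\le M\sigma^{-\Lambda^C}$. Summing over $J$ and $p$ gives (1). $\square$

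## 4. Proof of Theorem 2

Let $I_1,\dots,I_N$ be the arcs mapped onto the edges. On $I_j$ we take $V$ equal to a constant $V_j$.

*Parameters.* By (4), each arc has length at least $1/M$. Near a given solution we use $3N-3$ parameters $s$, with the maximum norm. Of these, $2N$ move the directions of the edges. The arcs $I_1,I_2$ are fixed by the normalization. The other $N-3$ parameters are the relative changes in length of $I_3,\dots,I_N$, omitting the longest.

Let $h_s$ be the piecewise affine map from the old arcs to the new ones, so that $|h_s'-1|\le N|s|$. Write

$$g\circ h_s=f+i(\mathcal H_sf+\beta),\qquad f\in L^2(\mathbb T,\mathbb R^2),\quad\beta\in\mathbb R^2,$$

where $\mathcal H_s$ has kernel $\frac1{2\pi}h_s'(\theta')\cot\frac{h_s(\theta)-h_s(\theta')}2$.

For complex $s$ with $|s|\le c/N^2$, this kernel is bounded by $C/\operatorname{dist}(\theta,\theta')$. On each $I_j\times I_j$ it differs from the Hilbert kernel by a bounded function. Hilbert's inequality bounds the other blocks. In the variables $(f,\beta)$, the operator $A(s)$ therefore extends holomorphically in $s$, with norm at most $N^C$.

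*Reduction.* Split the domain into the subspace of Lemma 2(i) and its orthogonal complement $\mathbb R^K$, $K\le\Lambda^C$. Split the target into the image of that subspace and its orthogonal complement $\mathbb R^{K+2p}$. For $|s|\le r_0=\Lambda^{-C}$, the first diagonal block of $A(s)$ has an inverse of norm at most $\Lambda^C$. Taking the Schur complement, the equation $A(s)g=0$ becomes

$$g=g(s,u),\qquad \mathcal B(s)u=0,\qquad u\in\mathbb R^K,$$

with $g(s,u)$ linear in $u$. Rescale $(g,R)$ to $(\lambda g,\lambda^{-2}R)$ so that a coordinate $u_i$ of largest modulus equals $1$.

By (6), the $j$th edge is its unit tangent multiplied by the integral of $R|g|^2$ over the corresponding arc. The first $N-1$ edges determine the polygon, which we denote by $\Pi(s,u,R)$. On the slice $u_i=1$ we obtain a square system

$$\mathcal F(s,u,R)=\big(\mathcal B(s)u,\ \Pi(s,u,R)\big)=(0,\Gamma).\tag{13}$$

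It is holomorphic in $s$ for $|s|\le r_0$, with coefficients bounded by $M$. The map $\Pi$ is quadratic in $u$ and linear in $R$, and the solutions satisfy $|u|,|R|\le M$.

The logarithms of the arc lengths range over intervals of length $\Lambda^C$. Counting also the choices of $p$ and $i$, at most $\Lambda^{CN}$ systems (13), restricted to $|s|\le r_0/4$, account for all the discs spanning members of $\mathcal P_N(\Lambda)$.

*Transversality.* At a solution, suppose that a unit vector $\psi$ has scalar product at most $\eta$ with every unit variation of $Ag$. By (8),

$$\|A^*\psi\|\le C\eta,\qquad\Big|\int_{I_j}Y\Big|\le C\eta\quad(j=1,\dots,N).$$

On $I_j$ the matrix $V_j^*YV_j$ is symmetric and $V_j^*ZV_j$ is antisymmetric. So $\operatorname{tr}(Y(\theta')Z(\theta))=0$ for $\theta,\theta'\in I_j$, and hence $|\int\operatorname{tr}(yZ)|\le CN\eta$. Lemma 3 gives $\eta\ge1/M$.

It follows that the derivative of $\mathcal B(s)u$ has a right inverse of norm at most $M$. This remains true on the slice $u_i=1$, because the derivative in the direction $u$ vanishes.

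*The exceptional polygons.* The number of variables is at most $\Lambda^C$. By the implicit function theorem and a covering by balls of radius $1/M$, the solutions lie in a $(3N-3)$-dimensional submanifold of $\{\mathcal B(s)u=0\}$ of volume at most $M$.

At a solution where $d\mathcal F$ has a singular value below $\varepsilon$, the Jacobian of $\Pi$ along this submanifold is at most $M\varepsilon$. By the area formula, the polygons having such a solution, in any of the systems, fill a volume at most $M\varepsilon$. Choose $\varepsilon=e^{-t}/M$, so that this volume is at most $e^{-t}$.

*Counting.* For the remaining polygons we use Taylor approximation and Bézout's theorem, following Yomdin [15]. Replace $\mathcal F$ by its Taylor polynomial in $s$ of degree $d=\lceil\Lambda^Ct\rceil$. On $|s|\le r_0/2$, Cauchy's estimates bound the $C^1$ error by $M2^{-d}$, which we can make smaller than $\varepsilon^2/M$.

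The solutions of (13) under consideration are $\varepsilon/M$-separated. By the inverse function theorem, they give rise to distinct nondegenerate solutions of the polynomial system.

There are $m\le CN$ variables $(s,R)$ and $K-1$ variables $u$. Every equation has degree at most $d+1$ in the first group. All are affine in the second group, except for $3N-3$ which are quadratic. The two-homogeneous Bézout theorem [9] bounds the number of nondegenerate solutions by

$$\binom{m+K-1}{m}(d+1)^m\,2^{3N-3}\le(\Lambda t)^{CN}.$$

Summing over the systems proves (2). $\square$

## 5. Auxiliary lemmas

**Proof of Lemma 1.** Extend $U=\log|\Psi|$ to the Riemann sphere by $U(1/\bar z)=U(z)$. We first bound the total variation of $\Delta U$.

Let $\Gamma\in\mathcal C(\Lambda)$. A minimal disc spanning a regular $C^{2,\alpha}$ Jordan curve is $C^{2,\alpha}$ on $\overline D$ [11]. Differentiating $X_r\cdot X_\theta=0$ gives $\partial_r|X_\theta|^2=-2X_{\theta\theta}\cdot X_r$. On the circle, the subharmonic function $U_\varepsilon=\frac12\log(|\Psi|^2+\varepsilon)$ therefore satisfies

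$$|\partial_rU_\varepsilon|\le k_\Gamma|X_\theta|,$$

where $k_\Gamma$ is the curvature of $\Gamma$. By Green's formula, the Laplacian of its reflected extension has total variation at most $4\int k_\Gamma\,ds\le C\Lambda$. The bound passes to the limit $\varepsilon\to0$.

For a polygon, Schwarz reflection shows that $U$ is subharmonic away from the preimages $\tau_j$ of the vertices. Since $\Psi\in H^1$, we have $e^{U(z)}=O(|1-|z||^{-1})$ near the circle. The mean value inequality for $e^{U/2}$ improves this to $O(|z-\tau_j|^{-1})$ near $\tau_j$. Hence $\Delta U\ge-2\pi\sum\delta_{\tau_j}$. The total mass of $\Delta U$ is zero, so its total variation is at most $4\pi N$.

Each zero of $\Psi$ contributes an atom of mass at least $2\pi$, which proves the first assertion.

The function $U$ is a constant $U_0$ plus the logarithmic potential of $\Delta U$. Its mean over a disc of radius $r$ in $D$ thus differs from $U_0$ by at most $C\Lambda\log(2/r)$. By (4) and the Poisson formula, the image under $X$ of the circle of radius $1-1/M$ has diameter at least $1/2$. So $|\Psi|\ge c$ at some point of that circle. The mean value inequality at this point gives $U_0\ge-\Lambda^C$, and the second assertion follows. $\square$

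**Proof of Lemma 2.** (i) For a smooth curve put $\widetilde G=G$. For a polygon, consecutive values of $G$ are at distance at most $\pi-1/\Lambda$ in $SU(2)=S^3$. Indeed, they are related by $G\mapsto V_0GV_0^{\mathsf T}$, where $V_0$ lifts the rotation through the exterior angle. Give $\widetilde G$ the value $G$ at the middle of each edge and the geodesic midpoint of the two adjacent values at each vertex, and interpolate along geodesics.

In both cases $\widetilde G$ is a $\Lambda^C$-Lipschitz function of the point $X(e^{i\theta})$. Moreover, $\widetilde S=z^p\overline{\widetilde G}$ satisfies

$$\tfrac12(\widetilde S^*S+S^*\widetilde S)\ge\kappa:=1/(3\Lambda).$$

Splitting $\langle Sf,\widetilde Sf\rangle$ by means of $P_\pm$, we get

$$\kappa\|f\|\le\|P_+Sf\|+\|P_-\widetilde Sf\|\qquad(f\in H^2).\tag{14}$$

The same inequality holds for $S^*,\widetilde S^*$.

The Hilbert–Schmidt norm of the last operator in (14) is bounded by a constant times the $H^{1/2}$ seminorm of $\widetilde S$. This is at most $\Lambda^C$, by the bounds on $p$ and on the energy of $X$. Since (7) gives $\|P_+Sf\|\le2\|Af\|$, the lower bound in (i) follows.

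Inequality (14) and its adjoint version hold along the whole segment from $S$ to $\widetilde S$. The Toeplitz operator $P_+S$ is therefore Fredholm, with the same index as $P_+\widetilde S$. For a continuous invertible symbol, the index is minus the winding number of the determinant [4]. Here this gives $-2p$.

By (7), $\ker A$ is the fixed set of the antilinear involution $f\mapsto S^*\bar z\bar f$ of $\ker P_+S$. For real $\psi$ put $g^\sharp=\bar z\,\overline W\psi$. Then $S^*g^\sharp=W\psi=\bar z\,\overline{g^\sharp}$, and

$$\|A^*\psi\|=\|P_+S^*g^\sharp\|=\|P_-g^\sharp\| .\tag{15}$$

So $\ker A^*$ is likewise identified with a real form of $\ker P_+S^*$. Hence the real index of $A$ is $-2p$.

(ii) We first prove the following statement.

$(*)$ *Let $f\in H^2$ and $\frac12\le\|f\|\le1$. If $\|P_+Sf\|\le\kappa/8$ or $\|P_+S^*f\|\le\kappa/8$, then $|f|\ge1/M$ on some disc of radius $1/M$ contained in $\{|z|\le1-1/M\}$.*

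By (4), $\widetilde S$ is uniformly within $\kappa/8$ of one of its Fejér means, of degree $n\le M$. With this mean in place of $\widetilde S$, the last term of (14) depends only on the first $n$ Taylor coefficients of $f$. The corresponding Taylor polynomial therefore has norm at least $\kappa/4$. Thus $|f|\ge c\kappa$ somewhere on $|z|=1-1/(2n)$, and Cauchy's estimate gives $(*)$.

Apply $(*)$ to $g$. On the resulting disc we have $|\Psi|\le M$, so $|z^{p+1}R|\le M$ there by (5). This is a polynomial of degree at most $C\Lambda$, so it is bounded by $M$ on $\overline D$.

(iii) The Hilbert–Schmidt bound is obtained as in (i). Let $S_n$ be a Fejér mean of $S^*$ of degree $n\le M$, with $\|S^*-S_n\|_\infty$ smaller than a sufficiently small absolute constant. By (7),

$$g=P_+(S_n\bar z\bar g)+P_+\big((S^*-S_n)\bar z\bar g\big).$$

The first term is a polynomial of degree at most $n$ and $L^2$ norm at most $1$, so its $L^4$ norm is at most $M$. By M. Riesz's theorem, the second term defines an operator of norm at most $1/2$ on both $L^2$ and $L^4$. The Neumann series gives $\|g\|_{L^4}\le M$. $\square$

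**Proof of Lemma 3.** Put $\eta=\|A^*\psi\|$ and $f=P_+g^\sharp$. We have $F=zg\,(g^\sharp)^{\mathsf T}$. By (15), $F$ differs in $L^1$ by at most $\eta$ from $zgf^{\mathsf T}$, which belongs to $H^1$ and vanishes at $0$.

Write the traceless part of $zgf^{\mathsf T}$ as $Y_++iZ_+$. Then $\int Z_+\,d\theta=0$, which proves the first assertion.

Let $\Xi$ be a holomorphic function with $iz\,\Xi'=Y_++iZ_+$ and $\Xi(1)=0$. Its Hermitian part $y_+$ is harmonic. On the circle it satisfies $\partial_\theta y_+=Y_+$ and $\partial_ry_+=Z_+$. Green's formula gives

$$\int_D|\Xi'|^2=\int\operatorname{tr}(y_+Z_+)\,d\theta=\int\operatorname{tr}(yZ)\,d\theta+O(\eta).$$

Removing the trace from a $2\times2$ matrix of rank one loses at most half of its squared Hilbert–Schmidt norm. Hence $|\Xi'|^2\ge\frac12|g|^2|f|^2$.

We may assume $\eta\le\kappa/16$. Then (15) shows that $(*)$ applies to $f$, so $|f|\ge1/M$ on a disc of radius $1/M$. By Lemma 1, (5) and Lemma 2(ii), the concentric disc of half that radius contains a point where $|g|\ge1/M$. Since $|g|^2|f|^2$ is subharmonic, its integral over $D$ is at least $1/M$. This proves the second assertion. $\square$
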